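\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\eop}{\hfill\rule{3mm}{3mm}\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Burkholder type inequalities for differential forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $L^p$ norm of $(dd^*-d^*d)(a-\Delta)^{-1}$ on $q$-forms, $0<q<n$, is
shown to equal $\max(p-1,\frac1{p-1})$ on every complete Riemannian
$n$-manifold whose Weitzenb\"ock curvature in degree $q$ is at least $-a$.
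For $\R^n$ this was conjectured by Iwaniec and Martin, and for the plane it is
Iwaniec's conjecture on the Beurling--Ahlfors transform. Riesz transforms and
derivatives of the heat semigroup on forms are estimated independently of
dimension and degree. The optimal exponent is found in Meyers' theorem for
all $n$, and in Gehring's theorem for $n=3$ and all even $n$.
\end{abstract}

\noindent
{\large In\'egalit\'es de type Burkholder pour les formes diff\'erentielles}

\medskip\noindent
R\'esum\'e : On calcule la norme dans $L^p$ de la transformation de
Beurling--Ahlfors sur les formes, lorsque la courbure de Weitzenb\"ock est
minor\'ee. Les conjectures d'Iwaniec et d'Iwaniec--Martin sur cette norme en
r\'esultent.

\bigskip\noindent
{\Large Version fran\c caise abr\'eg\'ee}

\medskip\noindent
{\bf A.} On consid\`ere une vari\'et\'e riemannienne compl\`ete de dimension
$n$, dont la courbure de Weitzenb\"ock v\'erifie $\cR^q\ge-a$, avec $a\ge0$.
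Posons $p^*=\max(p,p/(p-1))$.

\smallskip\noindent
Th\'eor\`eme 1. {\it Pour $0<q<n$ et $1<p<\infty$, l'op\'erateur
$(dd^*-d^*d)(a-\Delta)^{-1}$ est de norme $p^*-1$ sur les $q$-formes de $L^p$.}

\smallskip
La preuve fait appara\^\i tre la fonction de Burkholder \`a partir d'un
probl\`eme d'obstacle. La courbure n'y entre que par la formule de
Feynman--Kac.

\medskip\noindent
{\bf B.} \underline{Estimations de $dP_t\phi$ et $d^*P_t\phi$.}
Pour $1<p\le2$, la norme de $(d+d^*)(a-\Delta)^{-1/2}$ est au plus $p^*-1$.
On en tire des estimations du semi-groupe ind\'ependantes de $n$, de $q$ et de
$\cR^{q\pm1}$.

\medskip\noindent
{\bf C.} \underline{Exposants d'int\'egrabilit\'e.}
L'exposant critique de Meyers vaut $2K/(K-1)$ en toute dimension. Celui des
applications $K$-quasir\'eguli\`eres vaut $nK/(K-1)$ si $n$ est pair.

\medskip\noindent
{\bf D.} \underline{La dimension trois.}
Une variante non lin\'eaire de la m\'ethode donne ce dernier r\'esultat pour
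$n=3$.

\pagebreak

\noindent
{\bf A.} Throughout, $M$ is a complete Riemannian manifold of dimension
$n\ge2$ without boundary, and $\Delta=-(dd^*+d^*d)$ is its Hodge Laplacian,
self-adjoint on $L^2$ forms. The Weitzenb\"ock curvature $\cR^q$ is defined by
$\Delta=\operatorname{trace}\nabla^2-\cR^q$ on $q$-forms. Thus $\cR^0=0$ and
$\cR^1$ is the Ricci tensor. Suppose that $\cR^q\ge-a$ for a constant $a\ge0$.
The semigroup $P_t=e^{t\Delta/2}$ then has the Feynman--Kac representation
$P_t\phi=\E\,\phi(W_t\,\cdot)$. Here $W_t$ is the damped translation of
$q$-vectors along Brownian paths, and only paths which have not exploded by
time $t$ are counted; see \cite{DT}. Since $|W_t|\le e^{at/2}$,
\begin{equation}\label{FK}
\|P_t\phi\|_\infty\le e^{at/2}\|\phi\|_\infty,\qquad \phi\in L^2\cap L^\infty .
\end{equation}
All $L^p$ norms refer to the Euclidean norm on the fibres.

The Bismut type formulae of Elworthy and Li \cite{EL} extend (\ref{FK}) to
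$dP_t\phi$, $d^*P_t\phi$, $dd^*P_t\phi$ and $d^*dP_t\phi$, with bounds in terms
of $\cR^q$ and $\cR^{q\pm1}$. The last two bounds are of order $1/t$. They
therefore just fail to control the operator
\begin{equation}\label{S}
S=(dd^*-d^*d)(a-\Delta)^{-1}
 =\frac12\int_0^\infty e^{-at/2}(dd^*-d^*d)P_t\,dt .
\end{equation}
For $a=0$ this operator, and the similar ones below, are understood as strong
limits in $L^2$ as $a\downarrow0$. In that case $S$ is $+1$ on exact forms,
$-1$ on coexact forms and $0$ on harmonic forms, so it governs the Hodge
decomposition in $L^p$. We find its norm. Write $p^*=\max(p,p/(p-1))$.

\begin{theorem}\label{th:main}
Let $M$ be complete, $0<q<n$, and $\cR^q\ge-a$ with $a\ge0$. For $1<p<\infty$
and every $q$-form $\phi\in L^2\cap L^p$,
\begin{equation}\label{main}
\|S\phi\|_p\le(p^*-1)\,\|\phi\|_p .
\end{equation}
The constant is best possible on each such $M$.
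\end{theorem}

If one-forms on $\R^2$ are identified with complex functions, $S$ is the
Beurling--Ahlfors transform $\bar\partial f\mapsto\partial f$ followed by
complex conjugation. So the flat case reads:

\begin{corollary}\label{cor:flat}
On $q$-forms in $\R^n$, $0<q<n$, the operator $(dd^*-d^*d)(-\Delta)^{-1}$ has
$L^p$ norm $p^*-1$. In particular the Beurling--Ahlfors transform has norm
$p^*-1$ on $L^p(\mathbb C;\mathbb C)$.
\end{corollary}

The planar statement was conjectured by Iwaniec \cite{Iw82} and the general one
by Iwaniec and Martin \cite{IM93,IM01}. The lower bound goes back to Lehto
\cite{Lehto}. Earlier upper bounds came from Burkholder's inequality for
martingale transforms \cite{Burk}. In the plane Ba\~nuelos and Wang \cite{BW}
obtained $4(p^*-1)$, and Ba\~nuelos and Janakiraman \cite{BJ} obtained
$1.575(p^*-1)$. In $\R^n$ Hyt\"onen \cite{Hyt}, improving on \cite{BL},
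obtained $(\frac n2+1)(p^*-1)$. X.-D.~Li \cite{XDL11} carried the martingale
method over to manifolds.

We use (\ref{FK}) but no martingale transforms. The starting point is an idea
of Ouyang, Spector and Stockdale \cite{OSS}, who proved a dimension free weak
type $(1,1)$ bound for the Riesz transform. They split a function by means of an
obstacle problem, in such a way that the transform of the unbounded part
vanishes outside a set of controlled measure. We make such a splitting for
forms, and observe that it yields an integral inequality for the function
\[
L(x,y)=\begin{cases}x^2-y^2,& x+y\le1,\\ 2x-1,& x+y\ge1,\end{cases}
\qquad x,y\ge0,
\]
of Burkholder and \v Sver\'ak \cite{Sv}. In the plane that inequality is known
as \v Sver\'ak's conjecture. The passage from it to $L^p$ bounds, Step 3 below,
is taken from Baernstein and Montgomery-Smith \cite{BM}. The use of an invariant
convex set in Step 1 is in the manner of Brezis and Stampacchia \cite{BS}.

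\begin{proposition}\label{pr:key}
Let $\cA$ be a self-adjoint operator on $L^2$ $q$-forms with
$\cA\ge\varepsilon>0$. Let $\cD$ be a linear map from $\Dom\cA$ to $L^2$ forms.
Assume that
\begin{itemize}
\item[(i)] $\|e^{-t\cA}\phi\|_\infty\le\|\phi\|_\infty$ for $t>0$ and
$\phi\in L^2\cap L^\infty$;
\item[(ii)] $\|\cD v\|_2\le\|\cA v\|_2$ for $v\in\Dom\cA$;
\item[(iii)] $\cD v=0$ almost everywhere on $\{v=0\}$, for $v\in\Dom\cA$.
\end{itemize}
Then $T=\cD\cA^{-1}$ satisfies
\begin{equation}\label{sverak}
\int_M L(|\phi|,|T\phi|)\ge0,\qquad\phi\in L^2,
\end{equation}
and $\|T\phi\|_p\le\frac1{p-1}\|\phi\|_p$ for $1<p\le2$ and $\phi\in L^2\cap L^p$.
\end{proposition}

\noindent{\bf Proof.}
{\it Step 1: the splitting.} Let $(\cdot,\cdot)$ be the $L^2$ inner product. Fix
$R>\|\phi\|_2$ and put
\[
\mathcal C=\{\nu\in L^2:\ |\nu|\le1\ \hbox{a.e.},\ \|\nu\|_2\le R\}.
\]
This set is convex and weakly compact. The continuous convex function
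$\nu\mapsto(\cA^{-1}(\phi-\nu),\phi-\nu)$ therefore has a minimiser
$\mu\in\mathcal C$. Set $v=\cA^{-1}(\phi-\mu)$. Then $v\in\Dom\cA$, and
\begin{equation}\label{VI}
\phi=\mu+\cA v,\qquad (v,\nu-\mu)\le0\quad\hbox{for all }\nu\in\mathcal C .
\end{equation}
By (i) we may take $\nu=e^{-t\cA}\mu$, which gives $(e^{-t\cA}v-v,\mu)\le0$.
Divide by $t$ and let $t\to0$ to get $(\cA v,\mu)\ge0$, that is
\begin{equation}\label{energy}
\|\mu\|_2^2\le(\phi,\mu).
\end{equation}
In particular $\|\mu\|_2<R$. So for any $\nu\in L^2$ with $|\nu|\le1$ the form
$\mu+s(\nu-\mu)$ lies in $\mathcal C$ for small $s>0$, and the inequality in
(\ref{VI}) holds for this $\nu$ too. Let $\Omega=\{v\ne0\}$. Choose $\nu=v/|v|$
on a subset of $\Omega$ of finite measure, and $\nu=\mu$ elsewhere. This shows
that $\mu=v/|v|$ almost everywhere on $\Omega$. Hence $|\mu|=1$ on $\Omega$.

\smallskip
{\it Step 2: proof of (\ref{sverak}).} By (iii), $T\phi-T\mu=\cD v$ vanishes
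almost everywhere off $\Omega$. Using (ii) and then (\ref{energy}),
\[
\int_{M\setminus\Omega}|T\phi|^2\le\|T\mu\|_2^2\le\|\mu\|_2^2
\le2(\phi,\mu)-\|\mu\|_2^2 .
\]
With $x=|\phi|$ and $y=|T\phi|$ we thus have
\begin{equation}\label{pre}
\int_M\Big(2x|\mu|-|\mu|^2-y^2\,{\bf 1}_{M\setminus\Omega}\Big)\ge0 .
\end{equation}
Since $(x^2-y^2)-(2x-1)=(1-x)^2-y^2$, we have $L(x,y)\ge2x-1$ always, and
$L(x,y)\ge x^2-y^2$ when $x\le1$. Now consider the integrand in (\ref{pre}). On
$\Omega$ it equals $2x-1$. Off $\Omega$, because $|\mu|\le1$, it is at most
$x^2-y^2$ if $x\le1$, and at most $2x-1$ if $x\ge1$. So it never exceeds
$L(x,y)$. As $|L(x,y)|\le3(x+y)^2$ is integrable, (\ref{sverak}) follows.

\smallskip
{\it Step 3: integration over levels.} The case $p=2$ is (ii). Let $1<p<2$ and
$\kappa=1/(p-1)$. Splitting the integral at $t=x+y$ gives
\[
\int_0^\infty t^{p-1}L(x/t,y/t)\,dt=\frac2{p(2-p)}\,(\kappa x-y)(x+y)^{p-1}.
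\]
Apply (\ref{sverak}) to $\phi/t$ and integrate against $t^{p-1}dt$. Since
$L(x,y)\le\min(x^2,2x)$ and $\phi\in L^p$, the positive part of the integrand is
integrable on $(0,\infty)\times M$. We may therefore exchange the integrals,
and obtain
\begin{equation}\label{burk}
\int_M(\kappa|\phi|-|T\phi|)(|\phi|+|T\phi|)^{p-1}\ge0 .
\end{equation}
The $L^p$ bound follows on integrating Burkholder's pointwise inequality
\begin{equation}\label{major}
y^p\le\kappa^px^p-p^{2-p}(\kappa x-y)(x+y)^{p-1}.
\end{equation}
To check (\ref{major}) take $x+y=1$. It then says that
$F(x)=(1-x)^p-\kappa^px^p$ lies below its tangent at $x=1-1/p<\frac12$. The
function $F$ is concave up to some point of $(\frac12,1)$ and convex after it,
so only $x=1$ has to be examined. There the assertion is
$p^{2-p}(p-1)^{p-1}\le1$. This is the inequality of weighted arithmetic and
geometric means, as $(2-p)p+(p-1)^2=1$. \eop

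\noindent{\bf Proof of Theorem \ref{th:main}:}
Take $\cA=a+\varepsilon-\Delta$ and $\cD=dd^*-d^*d$. Condition (i) is
(\ref{FK}). Since $M$ is complete, $dd^*v$ and $d^*dv$ are orthogonal elements
of $L^2$ for $v\in\Dom\Delta$; see \cite{Str}. Hence
$\|\cD v\|_2=\|\Delta v\|_2\le\|\cA v\|_2$, which is (ii). By elliptic
regularity $v\in W^{2,2}_{\rm loc}$. The gradient of a Sobolev function vanishes
almost everywhere on its zero set, and two applications of this fact give (iii).

The identity $\|\cD v\|_2=\|\Delta v\|_2$ and the spectral theorem show that
$\cD\cA^{-1}\phi$ converges in $L^2$ as $\varepsilon\to0$, and the limit is
$S\phi$. So Proposition \ref{pr:key} and Fatou's lemma give (\ref{main}) for
$p\le2$. The operator $S$ is the product of a bounded real function of $\Delta$
with the difference of the orthogonal projections onto the closures of the exact
and the coexact forms. These factors commute, so $S$ is self-adjoint. Its norms
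on $L^p$ and $L^{p/(p-1)}$ are therefore equal, and it remains only to prove
sharpness for $p\le2$.

On $\R^2$ let $u=w(r)\,dx^1$, where $r=|x|$. Then
\[
|\Delta u|=|w''+w'/r|,\qquad|\cD u|=|w''-w'/r| .
\]
For $w=r^{2-2/p}$ both are multiples of $r^{-2/p}$, and
$|\cD u|=|\Delta u|/(p-1)$. Multiply $w$ by $\chi(r)-\chi(r/\delta)$, where
$\chi$ is smooth, compactly supported and equal to $1$ near $0$. As
$\delta\to0$ the two transition regions make bounded contributions to
$\|\Delta u\|_p^p$ and $\|\cD u\|_p^p$, while the region between them
contributes multiples of $\log(1/\delta)$. So $\|\cD u\|_p/\|\Delta u\|_p$ tends
to $1/(p-1)$.

The planar ratio for any test form $u$ is the limit, as $\delta\to0$, of the
ratios in $\R^n$ for the $q$-forms
$\chi(\delta|(x_3,\dots,x_n)|)\,u\wedge dx^3\wedge\dots\wedge dx^{q+1}$.
Finally, given a test form on $\R^n$, shrink it into normal coordinates at a
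point of $M$. For the resulting forms $u$ we have $S(a-\Delta)u=\cD u$, and
$\|\cD u\|_p/\|(a-\Delta)u\|_p$ tends to the Euclidean ratio. \eop

Since $|L(x,y)-L(x,y')|\le|y^2-y'^2|$, inequality (\ref{sverak}) also survives
the limit $\varepsilon\to0$, and holds with $T=S$. On $\R^2$ this proves
\v Sver\'ak's conjecture in the form stated in \cite{BM}. The function
$2x-L(x,y)$ is non-negative and equals $1$ for $x+y\ge1$. So we also get the
endpoint bound
\[
\operatorname{vol}\{|\phi|+|S\phi|\ge\lambda\}\le2\|\phi\|_1/\lambda,
\qquad\phi\in L^1\cap L^2 .
\]

\bigskip\noindent
{\bf B.} \underline{Estimates for $dP_t\phi$ and $d^*P_t\phi$.}
In Proposition \ref{pr:key} only $\cD$ has to be local, not $\cA$. It therefore
applies to Riesz transforms. Put $H=a-\Delta$, and now allow $0\le q\le n$.

\begin{theorem}\label{th:riesz}
Let $M$ be complete, $a\ge0$, and let $\phi\in L^2\cap L^p$ be a $q$-form. If
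$\cR^q\ge-a$ and $1<p\le2$, then
\[
\|(d+d^*)H^{-1/2}\phi\|_p\le(p^*-1)\|\phi\|_p .
\]
For $2\le p<\infty$ the same bound holds for $dH^{-1/2}\phi$ if
$\cR^{q+1}\ge-a$, and for $d^*H^{-1/2}\phi$ if $\cR^{q-1}\ge-a$.
\end{theorem}

Under curvature bounds in adjacent degrees these operators were estimated by
Bakry \cite{Bakry} and X.-D.~Li \cite{XDL10}. For functions on $\R^n$ the
constant in \cite{BW} is $2(p^*-1)$. For $q=0$ and $p\le2$ the curvature
hypothesis is void. Boundedness in that case is the Coulhon--Duong conjecture,
recently proved by Chen, Jiang, Li and Li \cite{CJLL}. We make no claim of
optimality in Theorem \ref{th:riesz}.

\medskip\noindent{\bf Proof.}
Take $\cA=(H+\varepsilon)^{1/2}$ and $\cD=d+d^*$. By subordination $e^{-t\cA}$
is an average of the operators $e^{-s(H+\varepsilon)}$, so (i) follows from
(\ref{FK}). For $v\in\Dom\cA$ we have
$\|\cD v\|_2=\|(-\Delta)^{1/2}v\|_2$ and $v\in W^{1,2}_{\rm loc}$. These give
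(ii) and (iii). Let $\varepsilon\to0$ as before. On a complete manifold $d$ and
$d^*$ commute with bounded functions of $\Delta$. So $dH^{-1/2}$ on $q$-forms
and $d^*H^{-1/2}$ on $(q+1)$-forms are adjoint to each other, and the assertions
for $p\ge2$ follow by duality. \eop

This leads to $L^p$ versions of the bounds in \cite{EL} from which $n$, $q$ and
$\cR^{q\pm1}$ have disappeared.

\begin{corollary}\label{cor:heat}
There are constants $C_p$, depending on $p$ alone, with the following property.
If $M$ is complete, $\cR^q\ge-a$ with $a\ge0$, and $\phi\in L^2\cap L^p$ is a
$q$-form, then for all $t>0$
\begin{align*}
\|dP_t\phi\|_p+\|d^*P_t\phi\|_p&\le C_p\,t^{-1/2}e^{at/2}\|\phi\|_p,&&1<p\le2,\\
\|dd^*P_t\phi\|_p+\|d^*dP_t\phi\|_p&\le C_p\,t^{-1}e^{at/2}\|\phi\|_p,&&1<p<\infty .
\end{align*}
\end{corollary}

\noindent{\bf Proof.}
On complex valued forms $e^{-zH}$ is a contraction of $L^2$ for
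$\operatorname{Re}z\ge0$. For $z>0$ it is a contraction of $L^\infty$ and $L^1$,
by the Feynman--Kac formula and symmetry. By Stein's interpolation argument
\cite[Ch.~III]{Stein} it is an analytic family of contractions of $L^p$ in the
sector $|\arg z|<\pi/p^*$. Cauchy's formula gives
$\|He^{-tH}\|_{p\to p}\le C_p/t$. The identity
\[
H^{1/2}e^{-tH}=\pi^{-1/2}\int_0^\infty He^{-(t+s)H}s^{-1/2}\,ds
\]
then gives $\|H^{1/2}e^{-tH}\|_{p\to p}\le C_pt^{-1/2}$. For
$u=e^{-tH/2}\phi=e^{-at/2}P_t\phi$, apply Theorem \ref{th:riesz} to $H^{1/2}u$
to get the first bound. For the second use
\[
(dd^*-d^*d)u=SHu,\qquad(dd^*+d^*d)u=Hu-au,\qquad a\|u\|_p\le\|Hu\|_p .
\]
If $q$ is $0$ or $n$, one of $dd^*u$, $d^*du$ vanishes and $S$ is not needed.
\eop

\bigskip\noindent
{\bf C.} \underline{Exponents of integrability.}
It is known from \cite{IM93,IS} that the norm of $S$ controls the integrability
of pairs of closed and coclosed forms. We repeat the argument with the exact
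constant. Let $K>1$ and $k=(K-1)/(K+1)$, and take $M=\R^n$, $a=0$.

\begin{corollary}\label{cor:pair}
Let $0<q<n$ and $r>2K/(K+1)$. Let $\alpha,\beta\in L^r_{\rm loc}$ be $q$-forms
on an open subset of $\R^n$ with
\[
d\alpha=0,\qquad d^*\beta=0,\qquad|\alpha-\beta|\le k|\alpha+\beta|\quad\hbox{a.e.}
\]
Then $\alpha,\beta\in L^p_{\rm loc}$ for all $p<2K/(K-1)$.
\end{corollary}

\noindent{\bf Proof.}
We may suppose $r<2K/(K-1)$. Work in a small ball. By the Poincar\'e lemma
$\alpha=d\xi$ and $\beta=d^*\zeta$ with $\xi,\zeta\in W^{1,r}_{\rm loc}$. Write
$\alpha-\beta=m(\alpha+\beta)$, where $m$ is a measurable field of linear maps
of norm at most $k$, extended by zero. For a cut-off function $\chi$ put
$\phi=d(\chi\xi)-d^*(\chi\zeta)$. Then $S\phi=d(\chi\xi)+d^*(\chi\zeta)$, so
\[
|\phi-mS\phi|\le C|d\chi|(|\xi|+|\zeta|).
\]
Take $s\in[r,2K/(K-1))$ with $1/r-1/s<1/n$. By Sobolev's theorem the right hand
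side is in $L^r\cap L^s$. Now $k(p^*-1)<1$ precisely for
$2K/(K+1)<p<2K/(K-1)$. So by Corollary \ref{cor:flat} the Neumann series for
$(1-mS)^{-1}$ converges on both $L^r$ and $L^s$. Therefore $\phi$ and $S\phi$
are in $L^s$, and $\alpha,\beta\in L^s_{\rm loc}$. Finitely many repetitions
reach any $p<2K/(K-1)$. \eop

Taking $\alpha=du$ and $\beta=\sigma\,du$ gives the optimal form of Meyers'
theorem \cite{Meyers}. For $n=2$ it is due to Leonetti and Nesi \cite{LN}.

\begin{corollary}\label{cor:meyers}
Let $\sigma$ be a measurable symmetric matrix field on an open subset of $\R^n$,
with $K^{-1}\le\sigma\le K$. Every solution $u\in W^{1,2}_{\rm loc}$ of
$\Div(\sigma\nabla u)=0$ is in $W^{1,p}_{\rm loc}$ for all $p<2K/(K-1)$.
\end{corollary}

Meyers' solution $u=x_1(x_1^2+x_2^2)^{(1-K)/(2K)}$ shows that this range cannot
be enlarged in any dimension.

For a matrix $A$ let $\rho(A)$ be its largest singular value. A map
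$f\in W^{1,n}_{\rm loc}$ from an open subset of $\R^n$ to $\R^n$ is
{\it $K$-quasiregular} if $\rho(Df)^n\le K\det Df$ almost everywhere. Thus $K$
bounds the outer dilatation. Gehring \cite{Gehring} discovered, for
homeomorphisms, that $Df$ is then locally integrable to some power greater
than $n$.

\begin{theorem}\label{th:qr}
Let $n=3$ or let $n$ be even. Every $K$-quasiregular map in dimension $n$ is in
$W^{1,p}_{\rm loc}$ for all $p<nK/(K-1)$.
\end{theorem}

The map $x\mapsto x|x|^{1/K-1}$ shows that the range is optimal. For $n=2$ this
is Astala's theorem \cite{Astala}. The statement has been conjectured for every
$n$, see \cite{IM01,Iw02}. We do not prove it for odd $n\ge5$.

\medskip\noindent{\bf Proof of Theorem \ref{th:qr} for $n=2q$:}
Following \cite{IM93}, let $\omega=dy^1\wedge\dots\wedge dy^q$, and put
$\alpha=f^*\omega$ and $\beta=*^{-1}f^*(*\omega)$. These are $L^2_{\rm loc}$
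forms with $d\alpha=0$, $d^*\beta=0$ and $\langle\alpha,\beta\rangle=\det Df$.
Where $\det Df=0$ we have $Df=0$, and both forms vanish. At any other point
choose oriented orthonormal bases in which $Df$ is diagonal, with positive
entries $s_i$. For a set $I$ of $q$ indices let $s_I=\prod_{i\in I}s_i$. Then
$\alpha_I=(s_I/s_{I^c})\beta_I$. Moreover $s_I/s_{I^c}=s_I^2/\det Df\le K$, and
likewise with $I$ and $I^c$ exchanged. Hence $|\alpha-\beta|\le k|\alpha+\beta|$.
By Corollary \ref{cor:pair}, $\det Df\in L^s_{\rm loc}$ for $s<K/(K-1)$, and the
same is then true of $\rho(Df)^n$. \eop

\bigskip\noindent
{\bf D.} \underline{Dimension three.}
There are now no forms of middle degree, and $S$ is of no direct use. Instead we
apply the obstacle problem of section A to the map itself. This is a kind of
Lipschitz truncation, and it truncates the pull backs of forms of all degrees
simultaneously. We aim at the integrand $\rho^{p-3}((1-3/p)\rho^3-\det)$, whose
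rank one convexity was proved by Iwaniec \cite{Iw02}.

For $3\times3$ matrices write $\langle A,B\rangle=\operatorname{trace}A^TB$ and
$|A|^2=\langle A,A\rangle$. Let $\cof B$ be the cofactor matrix, that is the
gradient of $\det$ at $B$. Define
\[
\Theta(A,B)=\tfrac12\langle B+\cof B,A-B\rangle+\det B-\det A .
\]
If $|B|^2=3$ then $|\det B|\le1$ and
\begin{equation}\label{theta}
\Theta(A,B)=\tfrac12\langle B+\cof B,A\rangle-\tfrac12(3+\det B)-\det A .
\end{equation}
Set
\[
N_0(A)=\max_{|B|^2=3}\Theta(A,B),\qquad
N(A)=\begin{cases}\max(N_0(A),0),&|A|^2\le3,\\ N_0(A),&|A|^2\ge3.\end{cases}
\]
The two definitions agree for $|A|^2=3$, because $\Theta(A,A)=0$. By
(\ref{theta}), $N_0(0)\le-1$, so $N$ vanishes in a neighbourhood of $0$.
Together with (\ref{theta}) this gives
\begin{equation}\label{lip}
|N(A)-N(A')|\le C(|A|+|A'|)^2|A-A'| .
\end{equation}
The next lemma takes the place of (\ref{sverak}).

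\begin{lemma}\label{le:int}
If $\T$ is a flat torus $\R^3/\ell\mathbb Z^3$ and $g\in W^{1,3}(\T;\R^3)$, then
$\int_\T N(Dg)\ge0$.
\end{lemma}

\noindent{\bf Proof.}
The function $V(B)=\frac13(|B|-\sqrt3)_+^3$ is convex and $C^2$, with
$0\le V''(B)\le2|B|$. For $\delta>0$ let $v$ minimise the coercive convex
functional
\[
\int_\T\Big(\tfrac12|v-g|^2+\delta^{-1}V(Dv)\Big)
\]
on $W^{1,3}(\T;\R^3)$. Put $A=Dg$, $B=Dv$ and $\Sigma=\delta^{-1}V'(B)\in L^{3/2}$.
Comparison with the zero map shows that
\begin{equation}\label{small}
(|B|-\sqrt3)_+\to0\quad\hbox{in $L^3$ as }\delta\to0 .
\end{equation}
The Euler--Lagrange equation is $v-g=\Div\Sigma$.

We first show that $\Sigma$ is weakly differentiable, as in \cite{CM}. Let
$\partial_h$ be a difference quotient of step $h$ in a coordinate direction.
Apply it to the equation and pair with $\partial_hv$ to get
\begin{equation}\label{dq}
\int_\T\langle\partial_h\Sigma,\partial_hB\rangle
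=\int_\T\langle\partial_h(g-v),\partial_hv\rangle .
\end{equation}
We have $\partial_h\Sigma=Q\,\partial_hB$, where $Q$ is the average of
$\delta^{-1}V''$ along a segment. So $Q$ is symmetric, non-negative, and bounded
in $L^3$ uniformly in $h$. It follows that
$\langle\partial_h\Sigma,\partial_hB\rangle\ge0$ and
$|\partial_h\Sigma|^2\le|Q|\langle\partial_h\Sigma,\partial_hB\rangle$. The right
hand side of (\ref{dq}) is bounded as $h\to0$. By H\"older's inequality
$\partial_h\Sigma$ is bounded in $L^{3/2}$, and so $\Sigma\in W^{1,3/2}$.

Letting $h\to0$ in (\ref{dq}) and summing over the three directions gives
$\int\langle B,A-B\rangle\ge0$. By Stokes' theorem and density,
$\int\det Dw=0$ for every $w\in W^{1,3}(\T;\R^3)$. Apply this to $w=v+s(g-v)$.
At $s=0$ and $s=1$ it gives $\int\det B=\int\det A=0$, and its derivative at
$s=0$ gives $\int\langle\cof B,A-B\rangle=0$. Consequently
\begin{equation}\label{pos}
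\int_\T\Theta(A,B)\ge0 .
\end{equation}

On the set $\{|B|^2\le3\}$ we have $\Sigma=0$. Since $\Sigma\in W^{1,3/2}$, it
follows that $v-g=\Div\Sigma=0$ almost everywhere there, and then that $A=B$
almost everywhere there. So $\Theta(A,B)=0\le N(A)$ on this set. Off it, compare
$B$ with $\sqrt3B/|B|$. In both cases
\[
\Theta(A,B)\le N(A)+C(1+|A|+|B|)^2(|B|-\sqrt3)_+ .
\]
Integrate, use (\ref{pos}), and let $\delta\to0$. The integral of the last term
tends to $0$ by (\ref{small}) and H\"older's inequality. \eop

\begin{lemma}\label{le:alg}
If $\rho(A)^3\le K\det A$ then $N(A)\le\psi(\rho(A))$, where $\psi(t)=0$ for
$t\le1$ and $\psi(t)=2(t-1)-(t^3-t)/K$ for $t\ge1$.
\end{lemma}

\noindent{\bf Proof.}
We claim that for real $x,y,z$ with $x^2+y^2+z^2=3$,
\begin{equation}\label{xyz}
E:=3+xyz-(x+yz)-(y+zx)\ge0 .
\end{equation}
For $|z|\le1$ this follows from
\[
2E=(x-1)^2+(y-1)^2+2z(x-1)(y-1)+(z-1)^2,
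\]
and for $z\ge1$ from
\[
2zE=\big(z(x+y)-1-z\big)^2+(z-1)^2(z^2+2z-1).
\]
For $z\le-1$ we have $|x+y|\le2$, $|1+z|\le1$ and $xyz\ge-1$, so again $E\ge0$.

Let $|B|^2=3$ and $b=\det B$. Write $B=R_1\operatorname{diag}(x,y,z)R_2$ with
rotations $R_1,R_2$ and real $x,y,z$. The singular values $m_1,m_2,m_3$ of
$B+\cof B$ are $|x+yz|$, $|y+zx|$ and $|z+xy|$. Reversing the signs of $x$ and
$z$ reverses that of $x+yz$, and preserves $y+zx$ and $b$. By this and symmetry,
(\ref{xyz}) gives $m_i+m_j\le3+b$ for $i\ne j$. The least $m_i$ is then at most
$2$, so $m_1+m_2+m_3\le5+b$. Therefore
\[
m_1u_1+m_2u_2+m_3u_3-2u_1u_2u_3\le3+b
\]
at the vertices of the cube $[0,1]^3$. The left side is affine in each $u_i$, so
this holds on the whole cube. Von Neumann's trace inequality now gives
\begin{equation}\label{U}
\langle B+\cof B,U\rangle\le3+b+2\det U
\qquad\hbox{if }\rho(U)\le1,\ \det U\ge0 .
\end{equation}

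Put $t=\max(1,\rho(A))$ and $U=A/t$. By (\ref{theta}), (\ref{U}) and $b\le1$,
\[
N_0(A)\le2(t-1)-(t^3-t)\det U .
\]
If $|A|^2\le3$ then $\det U\le t^{-3}$, and the right hand side is at least
$2(t-1)-(1-t^{-2})\ge0$. So it bounds $N(A)$ as well. It vanishes if $t=1$, and
$\det U\ge1/K$ if $t>1$. \eop

\noindent{\bf Proof of Theorem \ref{th:qr} for $n=3$:}
Fix $3<p<3K/(K-1)$. The positive constants $c,C$ will depend only on $p$ and
$K$. Let $I(\tau)=\int_\tau^\infty t^{-p-1}\psi(t)\,dt$. For $0<\tau\le1$,
\[
I(\tau)=\frac2{p-1}\Big(\frac1p-\frac1{K(p-3)}\Big)<0 .
\]
On $[1,\infty)$ the function $\psi(t)=(t-1)(2-t(t+1)/K)$ is first non-negative
and then negative. So $I(\tau)<0$ for all $\tau$. Also $\tau^{p-3}I(\tau)$ has a
negative limit at infinity. Thus $I(\tau)\le-c\min(1,\tau^{3-p})$.

For $\Lambda>0$ set
\[
\Phi(A)=\int_0^\Lambda\lambda^{p-1}N(A/\lambda)\,d\lambda,\qquad
G(A)=|A|^3\min(|A|,\Lambda)^{p-3}.
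\]
If $A\neq0$ and $\rho(A)^3\le K\det A$, Lemma \ref{le:alg} gives
\[
\Phi(A)\le\rho(A)^p\,I(\rho(A)/\Lambda)\le-c\,G(A).
\]
For any matrix $Z$ put $r=|A|+|Z|$. From (\ref{lip}) and the vanishing of $N$
near $0$,
\[
|\Phi(A+Z)-\Phi(A)|\le C|Z|\,r^2\min(r,\Lambda)^{p-3}.
\]
For a small $\eta=\eta(p,K)$ this is at most $\frac c2G(A)$ when
$|Z|\le\eta|A|$. Otherwise it is at most $C|Z|^p$. So, whenever
$\rho(A)^3\le K\det A$,
\begin{equation}\label{pert}
\Phi(A+Z)\le-\tfrac c2\,G(A)+C|Z|^p .
\end{equation}

Let $f$ be $K$-quasiregular, and let $\chi\ge0$ be smooth with compact support in
its domain. Regard $g=\chi f$ as a map on a large torus. Then $Dg=A+Z$, where
$A=\chi Df$ satisfies $\rho(A)^3\le K\det A$, and $Z=f\otimes d\chi$ is in $L^p$
by Sobolev's theorem. Apply Lemma \ref{le:int} to $g/\lambda$ and integrate in
$\lambda$. Fubini's theorem applies because $|N(A)|\le C|A|^3$ and $p>3$, and it
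gives $\int\Phi(Dg)\ge0$. By (\ref{pert}), $\int G(A)\le C\int|Z|^p$. Letting
$\Lambda\to\infty$ we conclude that
\[
\int|\chi Df|^p\le C\int|f|^p|d\chi|^p<\infty .
\]
\eop

\end{document}
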